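\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}

\title{Closing the Parity Gap for Edge Fault-Tolerant Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $k\ge 3$, every weighted $n$-node graph has a $(2k-1)$-spanner with $O_k(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn)$ edges that tolerates $f$ edge faults. Bodwin, Dinitz and Robelle proved this for odd $k$. For even $k$ they obtained a dependence of $f^{1/2}$ and conjectured that it is necessary. Our bound refutes their conjecture for every even $k\ge4$, and it matches the lower bound known under the girth conjecture. The spanner can be computed in polynomial time, and the hidden factor is $O(\min\{k,\log 2f\})$, down from $k^2$. When $f\ge\log n$, a second, nonconstructive argument makes the hidden factor an absolute constant.
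\end{abstract}

\section{Introduction}

A $t$-spanner of a weighted graph is a subgraph in which no distance grows by more than a factor $t$, called the stretch~\cite{PS89}. Alth\"ofer et al.~\cite{ADDJS93} showed that a greedy algorithm always finds a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges. This is best possible under the Erd\H{o}s girth conjecture~\cite{Erd64}, which asserts that some $n$-node graphs with $\Omega(n^{1+1/k})$ edges have no cycle of length at most $2k$. We study spanners whose guarantee survives the failure of a few edges.

\begin{definition}[Edge Fault-Tolerant Spanners]
A subgraph $H$ of $G=(V,E,w)$ is an \emph{$f$-EFT $t$-spanner} if $d_{H\setminus F}(u,v)\le t\cdot d_{G\setminus F}(u,v)$ for all nodes $u,v$ and every set $F$ of at most $f$ edges.
\end{definition}

Fault tolerance was first considered for geometric spanners~\cite{LNS98}. For general graphs, Chechik, Langberg, Peleg and Roditty~\cite{CLPR10} gave $f$-EFT $(2k-1)$-spanners with $O(fn^{1+1/k})$ edges. A sequence of papers~\cite{BDPW18,BP19,DR20,BDR21} lowered this to $O(f^{1-1/k}n^{1+1/k})$. That bound is tight for vertex faults under the girth conjecture, and it is tight for edge faults when $k=2$. For larger $k$, the known lower bound for edge faults is
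$$\Phi=\Phi(n,f,k):=f^{\frac12-\frac1{2k}}\,n^{1+1/k}+fn .$$

\begin{theorem}[EFT lower bounds \cite{BDPW18,BDR22}]\label{thm:lower}
Fix $k$ and assume the girth conjecture. For $1\le f<n$, there are $n$-node graphs all of whose $f$-EFT $(2k-1)$-spanners have $\Omega(\Phi)$ edges.
\end{theorem}

Bodwin, Dinitz and Robelle matched this for every fixed odd $k$.

\begin{theorem}[EFT upper bounds \cite{BDR22}]\label{thm:old}
Every $n$-node graph has an $f$-EFT $(2k-1)$-spanner with $O(k^2f^{\frac12-\frac1{2k}}n^{1+1/k}+kfn)$ edges if $k$ is odd, and with $O(k^2f^{1/2}n^{1+1/k}+kfn)$ edges if $k$ is even.
\end{theorem}

They conjectured that for even $k$ some graphs need $\Omega(f^{1/2}n^{1+1/k})$ edges, as happens for $k=2$, and they identified this gap as their main open question. Later work has turned to other fault models~\cite{BHP24,BL26} and other stretch guarantees~\cite{PT26}. To our knowledge, Theorem~\ref{thm:old} has not been improved.

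\begin{table}[t]
\centering\small
\begin{tabular}{llcl}
\toprule
\textbf{Spanner size} & \textbf{Range} & \textbf{Polytime?} & \textbf{Citation}\\
\midrule
$O(fn^{1+1/k})$ & all $k$ & \checkmark & \cite{CLPR10}\\
$O(f^{1-1/k}n^{1+1/k})$ & all $k$ & \checkmark & \cite{BP19,BDR21}\\
$O(k^2f^{1/2-1/(2k)}n^{1+1/k}+kfn)$ & odd $k$ & & \cite{BDR22}\\
$O(k^2f^{1/2}n^{1+1/k}+kfn)$ & even $k$ & & \cite{BDR22}\\
$O(k^{5/2}f^{1/2-1/(2k)}n^{1+1/k}+k^2fn)$ & odd $k$ & \checkmark & \cite{BDR22}\\
$O(k^{5/2}f^{1/2}n^{1+1/k}+k^2fn)$ & even $k$ & \checkmark & \cite{BDR22}\\
$O\big(\min\{k,\log 2f\}\,(f^{1/2-1/(2k)}n^{1+1/k}+fn)\big)$ & $k\ge3$ & \checkmark & \textbf{this paper}\\
$O(f^{1/2-1/(2k)}n^{1+1/k}+fn)$ & $k\ge3$, $f\ge\log n$ & & \textbf{this paper}\\
\bottomrule
\end{tabular}
\caption{Upper bounds for $f$-EFT $(2k-1)$-spanners.}\label{tab:prior}
\end{table}

\subsection{Our Results}

We show that the parity of $k$ plays no role once $k\ge3$. From here on, $O(\cdot)$ hides only absolute constants, and $\log$ is to base $2$.

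\begin{theorem}[Main Result]\label{thm:main}
For all integers $k\ge3$ and $f\ge1$, every weighted $n$-node graph has an $f$-EFT $(2k-1)$-spanner $H$ with
$$|E(H)|=O\Big(\min\{k,\log 2f\}\cdot\big(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn\big)\Big).$$
Such a spanner can be computed in deterministic polynomial time.
\end{theorem}

For fixed $k\ge3$ and $f=\lfloor n^{1/k}\rfloor$, this is $o(f^{1/2}n^{1+1/k})$. So the conjecture of~\cite{BDR22} is false for every even $k\ge4$, unconditionally. Under the girth conjecture, the worst-case spanner size is now known up to a constant factor for every fixed $k$. Theorem~\ref{thm:main} also improves the dependence on $k$ when $k$ is odd; see Table~\ref{tab:prior}.

\paragraph{Absolute Constants.} One would like the bound $O(\Phi)$, with no further factor, even when $k$ grows with $n$. We prove this as soon as $f$ is logarithmic.

\begin{theorem}\label{thm:const}
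Let $k\ge3$ and $f\ge1$. Every weighted graph with $n$ nodes and $m\le 2^fn$ edges has an $f$-EFT $(2k-1)$-spanner with $O(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn)$ edges. In particular, this holds for every graph when $f\ge\log n$.
\end{theorem}

Together, the two theorems give $O(\Phi\log\log n)$ edges for all $k\ge 3$ and all $f$. They give $O(\Phi)$ edges if $k$ is bounded, if $f$ is bounded, or if $f\ge\log n$. We do not prove $O(\Phi)$ in the remaining range, where $k$ and $f$ both grow and $f<\log n$. Our proof of Theorem~\ref{thm:const} also does not give a polynomial-time algorithm.

\section{Technical Overview}

\paragraph{Background.} The fault-tolerant greedy algorithm~\cite{BDPW18} scans the edges by weight. It keeps an edge when $f$ faults can destroy all of its short detours among the edges kept so far. Recording these faults gives a \emph{blocking set}~\cite{BP19}.

The analysis in~\cite{BDR22} counts $k$-edge paths in which light and heavy edges alternate. A \emph{counting lemma} shows that a dense graph has many such paths. A \emph{dispersion lemma} shows that few of them share both endpoints, since each heavy edge can be chosen in only $O_k(f)$ ways. For odd $k$, each factor of $f$ pays for two internal nodes, and the total is $f^{(k-1)/2}$. For even $k$, one node is left over and costs a full factor of $f$. This is the source of the gap.

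\subsection{Our Approach}

We keep this two-lemma plan, along with the edge peeling and random sampling that~\cite{BDR22} use for counting. We add three ingredients.

\paragraph{Paying $\sqrt f$ for one node.} Fix nodes $x,y$, and consider the unblocked paths $xuvy$ whose middle edge is heaviest. There are $O(f)$ of them, so their middle edges form a graph with $O(f)$ edges. In such a graph, the edges can be assigned to their endpoints so that each node receives $O(\sqrt f)$ of them. So on each of these paths, one of the two internal nodes costs only $O(\sqrt f)$ once the other three nodes are known. We build $k$-edge paths in which the leftover node is of this kind. The step needs $3$-edge paths, which explains why $k=2$ is an exception.

\paragraph{Dispersion without losses in $k$.} We show that paths with common endpoints form a weakly cross-intersecting system of set pairs, and we apply the argument behind Tuza's inequality~\cite{Tuz87}. This loses only a constant factor per edge. It also works when the fault sets are fractional, so the greedy algorithm can use a linear program at no cost in size. Relaxed greedy tests were used earlier, with a loss in size, in~\cite{DR20,BHP24}.

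\paragraph{Blocking against heavier edges.} The factor $\min\{k,\log 2f\}$ comes from the cost of finding paths whose weights alternate. Alternation is needed because the fault set of a greedy edge ignores heavier edges. For Theorem~\ref{thm:const} we abandon the greedy algorithm. We sample edges independently, each with the probability that it is needed given the rest of the sample. Brouwer's theorem supplies such probabilities. An entropy argument then produces fault sets that account for all short detours.

\section{From Spanners to Fractional Blocking}

Graphs are simple, and weights are positive.\footnote{Theorem~\ref{thm:main} uses only the order of the weights. In Theorem~\ref{thm:const}, replace zero weights by $\varepsilon$. Some one subgraph serves for arbitrarily small $\varepsilon$, and hence for $\varepsilon=0$.} We order the edges by weight and break ties in a fixed way. The words \emph{lighter} and \emph{heavier} refer to this order. Paths do not repeat nodes, and we often identify a path or subgraph with its edge set.

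A \emph{detour} for an edge $e$ is a path that joins the endpoints of $e$ and avoids $e$. To show that $H$ is an $f$-EFT $(2k-1)$-spanner, it suffices to show that for every edge $e\notin H$ and every set $F$ of at most $f$ edges, $H\setminus F$ contains a detour for $e$ of weight at most $(2k-1)w(e)$.

\begin{definition}[Blocking Functions]
Let $b(e,g)\ge0$ be given for all edges $e,g$ of $H$, with $b(e,e)=0$. Write $b(e,X)=\sum_{g\in X}b(e,g)$. We say that $b$ has \emph{capacity} $f$ if $b(e,E(H))\le f$ for all $e$.
\begin{itemize}
\item $b$ is an \emph{ordered blocking function} if $b(e,\pi)\ge1$ for every edge $e$ and every detour $\pi$ for $e$ in $H$ that has at most $2k-1$ edges, all lighter than $e$.
\item $b$ is a \emph{metric blocking function} if $b(e,\pi)\ge1$ for every edge $e$ and every detour $\pi$ for $e$ in $H$ with $w(\pi)\le(2k-1)w(e)$.
\end{itemize}
\end{definition}

Ordered blocking functions are a fractional form of the strong blocking sets of~\cite{BDR22}. Every metric blocking function is ordered. Both notions pass to subgraphs.

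\subsection{The Fractional Greedy Algorithm}

Start with $H=(V,\emptyset)$, and scan the edges of $G$ from lightest to heaviest. For each edge $e$, solve the following program over the current graph $H$:
$$\text{minimize}\ \sum_{g\in H}z_g\quad\text{subject to}\quad z\ge0,\quad \sum_{g\in\pi}z_g\ge1\ \text{ for every detour $\pi$ for $e$ with $|\pi|\le2k-1$.}$$
Add $e$ to $H$ if the optimum is at most $f$.

\begin{lemma}\label{lem:greedy}
The algorithm runs in polynomial time. Its output is an $f$-EFT $(2k-1)$-spanner with an ordered blocking function of capacity $f$.
\end{lemma}
\begin{proof}
A violated constraint can be found by a hop-bounded shortest path computation, so the program can be solved in polynomial time~\cite{GLS81}. Suppose that $e$ is rejected and $|F|\le f$. Then the indicator vector of $F\cap H$ is infeasible. So some detour with at most $2k-1$ edges, all lighter than $e$, avoids $F$. This proves the spanner property. For each accepted edge $e$, let $b(e,\cdot)$ be an optimal solution of its program, extended by zero.
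\end{proof}

\subsection{A Fixed-Point Construction}

For $q\in[0,1]^E$, let $J_q$ be the random set that contains each edge $e$ independently with probability $q_e$. The next lemma is proved by a sequential coupling in the style of Marton~\cite{Mar96}.

\begin{lemma}\label{lem:couple}
Let $X$ be distributed as $J_q$ conditioned on an event of probability $\delta>0$. Then $X$ can be coupled with a copy $Y$ of $J_{q/2}$ so that $\E|Y\setminus X|\le4\ln(1/\delta)$.
\end{lemma}
\begin{proof}
Number the edges $1,\dots,m$. Let $r_i$ be the conditional probability that $i\in X$, given $X\cap\{1,\dots,i-1\}$. Take independent uniform variables $U_i\in[0,1]$. Put $i$ in $X$ if $U_i<r_i$, and put $i$ in $Y$ if $U_i<q_i/2$. Both sets have the required laws, and $\E|Y\setminus X|=\sum_i\E\max\{q_i/2-r_i,0\}$.

Write $D(r\|s)$ for the relative entropy between Bernoulli distributions. For $r\le s$ we have $D(r\|s)\ge(s-r)^2/(2s)$. So if $r<s/2$, then $D(r\|s)\ge s/8\ge(s/2-r)/4$. Hence $\E|Y\setminus X|\le4\sum_i\E D(r_i\|q_i)$. By the chain rule, the last sum is the relative entropy of $X$ with respect to $J_q$, which is $\ln(1/\delta)$.
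\end{proof}

\begin{lemma}\label{lem:fixed}
Let $G$ have $n$ nodes and $m\le2^fn$ edges. Then $G$ has an $f$-EFT $(2k-1)$-spanner $H$ and a subgraph $H'$ with a metric blocking function of capacity $10f$ such that $|E(H)|\le8|E(H')|+2n$.
\end{lemma}
\begin{proof}
For $J\subseteq E$ and $e\in E$, let $c_e(J)$ be the least size of an edge set that meets every detour for $e$ in $J$ of weight at most $(2k-1)w(e)$. This number does not depend on whether $e\in J$, and it satisfies $c_e(Y)\le c_e(X)+|Y\setminus X|$.

The map $q\mapsto(\Pr[c_e(J_q)\le f])_{e\in E}$ is a continuous map from $[0,1]^E$ to itself. By Brouwer's theorem there is a $q$ with
$$q_e=\Pr[c_e(J_q)\le f]\qquad\text{for all }e\in E.$$
The graph $H=J_q\cup\{e:c_e(J_q)\le f\}$ is always an $f$-EFT $(2k-1)$-spanner, and $\E|E(H)|\le2\sum_eq_e$.

Now let $Y=J_{q/2}$ and $H'=\{e\in Y:c_e(Y)\le10f\}$. The indicator functions of the sets attaining $c_e(Y)$, restricted to $H'$, form a metric blocking function of capacity $10f$. Consider an edge with $q_e\ge2^{-f}$. Lemma~\ref{lem:couple}, applied to the event $c_e(J_q)\le f$, gives
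$$\E c_e(Y)\le f+4\ln(2^f)\le5f .$$
By Markov's inequality and independence, $\Pr[e\in H']\ge q_e/4$. The other edges have total probability at most $2^{-f}m\le n$. Therefore $\sum_eq_e\le4\,\E|E(H')|+n$. Choose an outcome of $H$ with at most its expected size and, separately, an outcome of $H'$ with at least its expected size.
\end{proof}

\section{From Fractional Blocking to Extremal Density Bounds}

It remains to prove the following.

\begin{theorem}\label{thm:tech}
Let $k\ge3$ and $f\ge1$, and let $H$ be an $n$-node graph with a blocking function $b$ of capacity $f$. Then
$$|E(H)|=\begin{cases}O(\min\{k,\log2f\}\cdot\Phi)&\text{if $b$ is ordered,}\\ O(\Phi)&\text{if $b$ is metric.}\end{cases}$$
\end{theorem}

The ordered case and Lemma~\ref{lem:greedy} give Theorem~\ref{thm:main}. The metric case and Lemma~\ref{lem:fixed} give Theorem~\ref{thm:const}. We prove both cases together. In the metric case we assume $k\ge7$, since for smaller $k$ it follows from the ordered case.

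\subsection{Proof Preliminaries}\label{sec:prelim}

Write $m=|E(H)|$. As in~\cite{BDR22}, we may make two assumptions at the cost of a constant factor.
\begin{enumerate}
\item \emph{Every edge $g$ satisfies $\sum_eb(e,g)\le2f$.} These sums total at most $fm$. So at most half of the edges violate the inequality, and we delete them.
\item \emph{The maximum degree $\Delta$ is at most $6m/n$.} We may assume $m\ge n$. Split each node into as few nodes of degree at most $\lceil m/n\rceil$ as possible. This leaves at most $3n$ nodes. A detour in the new graph projects to a walk that contains a detour in the old graph, so $b$ is still a blocking function of the same kind. We let $n$ denote the new number of nodes.
\end{enumerate}

Call an edge set $X$ \emph{clean} if $b(e,X)<1/2$ for every $e\in X$. Subsets of clean sets are clean. A clean subgraph has no cycle with at most $2k$ edges, because the rest of the cycle would be a detour $\pi$ for its heaviest edge $e$ with $b(e,\pi)\ge1$. Hence in a clean subgraph, every non-backtracking walk with at most $2k$ edges is a path.

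Say that an edge $e$ of a path $I$ \emph{controls} $I$ if the following holds:
\begin{itemize}
\item in the ordered case, $|I|\le k$ and $e$ is the heaviest edge of $I$;
\item in the metric case, $w(I)\le k\cdot w(e)$.
\end{itemize}
In both cases, a path with at most $k$ edges is controlled by its heaviest edge.

\begin{definition}[Admissible Paths]
A \emph{marked path} is a directed path in which some edges are marked. It is \emph{admissible} if every subpath that contains a marked edge is controlled by its heaviest marked edge.
\end{definition}

A \emph{peak} of a path is an edge that has two neighboring edges on the path and is heavier than both. A path with an odd number of edges is \emph{alternating} if all its edges in even positions are peaks. The \emph{natural marking} of a path marks each edge that is heavier than at least one of its neighbors. It has three properties.
\begin{itemize}
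\item No two consecutive edges are unmarked.
\item In a subpath that contains a marked edge, the heaviest edge is marked. In particular, a naturally marked path with at most $k$ edges is admissible.
\item A path with $j$ peaks has at least $j+1$ unmarked edges. Indeed, deleting the peaks leaves $j+1$ nonempty pieces, and the lightest edge of each piece is unmarked.
\end{itemize}

The next definition is the one that handles even $k$. Let $\T$ be the set of all clean alternating $3$-edge paths of $H$, taken in both directions.

\begin{definition}[Thin Paths]
A path $xuvy\in\T$ is \emph{thin} if
$$|\{u':xu'vy\in\T\}|\le|\{v':xuv'y\in\T\}|.$$
\end{definition}

Reversing the path exchanges the two sides of this inequality. So every path in $\T$ is thin in at least one direction. We can now describe the objects that we count.

\begin{definition}[Certificates]
A \emph{certificate} is an object of one of the following two types.
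\begin{itemize}
\item \emph{Type I.} A clean admissible path with between $k$ and $2k$ edges, in which no two consecutive edges are unmarked and at least $\frac{k+1}2-\frac{k}{\log2f}$ edges are unmarked.
\item \emph{Type II} (only for even $k$). A clean admissible path $v_0v_1\cdots v_k$ whose marked edges are those in positions $3,5,\dots,k-1$, together with one extra edge that is not on the path. The extra edge is either $v_2y$ with $v_0v_1v_2y$ thin, or $v_0y$ with $v_2v_1v_0y$ thin.
\end{itemize}
We write $|Z|$ for the number of edges of a certificate $Z$. For Type II this is $k+1$.
\end{definition}

\subsection{Counting Lemma for Certificates}

We use two tools to find certificates. The first is a two-sided form of the peeling argument in~\cite{BDR22}.

\begin{lemma}[Peeling]\label{lem:peel}
Let $S$ be a clean subgraph on $N$ nodes. Put $S_0=S$, and obtain $S_{j+1}$ from $S_j$ by deleting the lightest and the heaviest edge at every node.
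\begin{enumerate}
\item[(a)] If $|E(S)|>2rN$, then $S_r$ has an edge. From either endpoint of any edge of $S_r$, we can continue along up to $r$ further edges, the $i$th of which lies in $S_{r-i}\setminus S_{r-i+1}$. At each step we may choose whether the new edge is lighter or heavier than the previous one.
\item[(b)] If $t\le k$ is odd and $|E(S)|\ge3tN$, then $S$ contains $N$ edge-disjoint alternating $t$-edge paths.
\end{enumerate}
\end{lemma}
\begin{proof}
Each round deletes at most $2N$ edges. For $j\ge1$, an edge of $S_j$ has at each endpoint both a lighter and a heavier edge in $S_{j-1}\setminus S_j$. This gives (a). The edges of the resulting walk are distinct. So (a) produces an alternating $t$-edge path whenever more than $2tN$ edges remain. Removing such paths one at a time gives (b).
\end{proof}

The second tool joins short paths into long ones. Suppose that a clean subgraph on $N$ nodes contains $N$ edge-disjoint paths. View each path as an edge between its endpoints. The resulting multigraph has a cycle. So some of the paths, suitably directed, concatenate to a closed walk with no repeated edge. Traversing this walk periodically gives an infinite non-backtracking walk, which we call a \emph{tour} of the paths. Any at most $2k$ consecutive edges of a tour form a path.

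Set $\lambda=9\min\{k,\log2f\}$ in the ordered case, and $\lambda=9\cdot288$ in the metric case.

\begin{lemma}[Weak Counting Lemma]\label{lem:weak}
Every clean subgraph $S$ of $H$ with more than $\lambda n$ edges contains a certificate.
\end{lemma}
\begin{proof}[Proof in the ordered case]
Let $t$ be the least odd integer with $t\ge\log2f$. Then $t\le3\log2f$, so $|E(S)|>3\min\{t,k\}\,n$.

\emph{Case 1: $t\le k$.} By Lemma~\ref{lem:peel}(b), there is a tour of alternating $t$-edge paths. Take $k$ consecutive edges of the tour, starting at the beginning of one of these paths. The first $k-1$ edges split into at most $2k/t$ blocks, each an initial segment of an alternating path. A block with $s$ edges contains at least $(s-1)/2$ peaks of our $k$-edge path. So there are at least $(k-1)/2-k/t$ peaks in all. The natural marking gives a Type I certificate.

\emph{Case 2: $t>k$ and $k$ is odd.} Lemma~\ref{lem:peel}(b) gives an alternating $k$-edge path. It has $(k-1)/2$ peaks, so its natural marking is a Type I certificate.

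\emph{Case 3: $t>k$ and $k$ is even.} Take an edge $uv\in S_k$, in the notation of Lemma~\ref{lem:peel}. Let $ux$ and $vy$ be the lightest edges of $S$ at $u$ and $v$. Neither is in $S_1$, and $xuvy\in\T$. By symmetry we may assume that $xuvy$ is thin.

Continue from $uv$ through $v$ along $k-2$ further edges, alternately heavier and lighter, starting with a heavier one. These edges lie in $S_1$, so they differ from $ux$ and $vy$. We obtain a path that starts with $x,u,v$, avoids the edge $vy$, and has its edges ordered as
$$e_1<e_2<e_3>e_4<e_5>\cdots>e_k .$$
Mark $e_3,e_5,\dots,e_{k-1}$. In a subpath that contains a marked edge, every unmarked edge has a heavier neighbor within the subpath. So the heaviest edge of the subpath is marked, and the path is admissible. With the extra edge $vy$, it is a Type II certificate.
\end{proof}

\begin{proof}[Proof in the metric case]
Say that an edge has \emph{scale} $j$ if its weight lies in $[2^j,2^{j+1})$.

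\emph{Case 1: for some $N\ge 1$, some $N$-node subgraph of $S$ has at least $9N$ edges, all of the same scale.} By Lemma~\ref{lem:peel}(b), this subgraph contains $N$ edge-disjoint members of $\T$. Direct each one so that it is thin, and drop its last edge. Take a tour of the resulting $2$-edge paths, and let $e$ be the heaviest edge of the tour.
\begin{itemize}
\item If $k$ is odd, take $k$ consecutive edges of the tour so that $e$ is in an even position $i$ with $\frac{k-1}2\le i\le\frac{k+3}2$. Mark the even positions.
\item If $k$ is even, traverse the tour in the direction in which $e$ comes first in its $2$-edge path. Take $k$ consecutive edges so that $e$ is in the odd position $i\in\{k/2,\,k/2+1\}$. Mark positions $3,5,\dots,k-1$. The first two edges form one of our $2$-edge paths, and its dropped edge is not on the tour.
\end{itemize}
In both cases $e$ is marked, and it controls every subpath that contains it. A subpath $I$ that avoids $e$ has at most $(k+1)/2$ edges. Since all weights are within a factor $2$, every edge $e'\in I$ satisfies
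$$w(I)\le(2|I|-1)\,w(e')\le k\,w(e').$$
So the path is admissible. For odd $k$ it is a Type I certificate. For even $k$, together with the dropped edge, it is a Type II certificate.

\emph{Case 2: there is no such subgraph.} Then every nonempty subgraph of a single scale has a node of degree less than $18$. By removing such nodes repeatedly, we can orient each scale with out-degrees less than $18$. At each node, give the out-edges of each scale distinct labels from $\{1,\dots,18\}$.

Choose a label, a residue modulo $4$, and a node set $U$, independently and uniformly at random. Keep the edges that have the chosen label, have scale in the chosen residue class, and are directed from $U$ to its complement. Each edge is kept with probability $1/288$, so some outcome $S'$ has at least $9n$ edges. The graph $S'$ is bipartite with $U$ as one side. Any two of its edges at a node of $U$ differ in weight by a factor of at least $8$.

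Take a tour of alternating $3$-edge paths in $S'$, and let $P$ consist of $\lfloor k/2\rfloor$ consecutive ones. Then $k\le|P|\le3k/2$. The natural marking of $P$ leaves at least $\lfloor k/2\rfloor+1\ge(k+1)/2$ edges unmarked. To check admissibility, let $I$ be a subpath with $h$ edges and heaviest edge $e$. At least $h/2-1$ internal nodes of $I$ lie in $U$. Each of them has its own pair of edges on $I$, and one edge of the pair weighs at most $w(e)/8$. Since $k\ge7$,
$$\frac{w(I)}{w(e)}\le h-\frac78\Big(\frac h2-1\Big)=\frac{9h}{16}+\frac78\le\frac{27k}{32}+\frac78\le k .$$
So $P$ is admissible, and it is a Type I certificate.
\end{proof}

\begin{lemma}[Full Counting Lemma]\label{lem:count}
Let $p=4\lambda n/m$, and suppose that $p\le1/(8f)$. Then $\sum_Zp^{|Z|}\ge n$, where the sum is over all certificates in $H$.
\end{lemma}
\begin{proof}
Let $R$ contain each edge independently with probability $p$, and let $S=\{e\in R:b(e,R)<1/2\}$. Then $S$ is clean. Given that $e\in R$, the expectation of $b(e,R)$ is at most $pf\le1/8$, so $e\in S$ with probability at least $3/4$. Thus $\E|S|\ge3\lambda n$.

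While more than $\lambda n$ edges of $S$ remain, Lemma~\ref{lem:weak} provides a certificate, and we delete one of its edges. This finds at least $|S|-\lambda n$ distinct certificates in $R$. A certificate $Z$ lies in $R$ with probability $p^{|Z|}$. Taking expectations gives $\sum_Zp^{|Z|}\ge2\lambda n\ge n$.
\end{proof}

\subsection{Dispersion Lemma for Admissible Paths}

The \emph{skeleton} of a marked path is the list of its marked edges, with their positions and directions.

\begin{lemma}[Dispersion Lemma]\label{lem:disp}
There is an absolute constant $C\ge4$ with the following property. For all nodes $s,t$ and all $\ell\ge1$ and $a\ge0$, the clean admissible $s\leadsto t$ paths with $\ell$ edges and at most $a$ marked edges have at most $C^\ell f^a$ distinct skeletons.
\end{lemma}
\begin{proof}
Number the nodes. We assign to each marked path $P$ a string $\sigma(P)$, called its \emph{shape}. If $P$ has no marked edge, then $\sigma(P)$ consists of $|P|$ dots. Otherwise write $P=P_1\,e\,P_2$, where $e$ is the heaviest marked edge, and set $\sigma(P)=(\,\sigma(P_1)\pm\sigma(P_2)\,)$. The sign records whether $e$ is traversed from its lower-numbered endpoint. A shape has length at most $3\ell$ and uses five symbols, so there are at most $6^{3\ell}$ shapes.

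Fix a shape, and choose one path for each skeleton that occurs with this shape. For each chosen path $P$, let $A(P)$ be its set of marked edges, and let
$$\Gamma(P)=\{e:\ e\in P\ \text{ or }\ b(e,P)\ge1/2\}\setminus A(P).$$
By the first assumption of Section~\ref{sec:prelim},
$$|\Gamma(P)|\le\ell+2\sum_{g\in P}\sum_eb(e,g)\le5f\ell .$$

We claim that for distinct chosen paths $P$ and $P'$, either $A(P)$ meets $\Gamma(P')$ or $A(P')$ meets $\Gamma(P)$. Split both paths recursively at their heaviest marked edges. As long as these edges agree, the common shape ensures that corresponding pieces have the same endpoints. The skeletons differ, so we eventually reach pieces $I\subseteq P$ and $I'\subseteq P'$ with the same endpoints and with different heaviest marked edges $e$ and $e'$. By symmetry, assume that $e$ is heavier than $e'$.

If $e\in I'$, then $e$ is unmarked in $P'$ by the choice of $e'$, and so $e\in\Gamma(P')$. Otherwise $(I\setminus\{e\})\cup I'$ contains a detour $\pi$ for $e$. By admissibility, $e$ controls $I$ and $e'$ controls $I'$. In the ordered case, it follows that $\pi$ has at most $2k-1$ edges, all lighter than $e$. In the metric case, it follows that
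$$w(\pi)\le(k-1)w(e)+k\,w(e')\le(2k-1)w(e).$$
In both cases $b(e,P)+b(e,P')\ge b(e,\pi)\ge1$. Since $P$ is clean, $b(e,P')>1/2$. Since $P'$ is clean, this forces $e\notin P'$. Hence $e\in\Gamma(P')$, which proves the claim.

We finish with Tuza's argument~\cite{Tuz87}. Let $R$ contain each edge independently with probability $1/(2f)$. For each chosen $P$, consider the event that $A(P)\subseteq R$ and $\Gamma(P)\cap R=\emptyset$. By the claim, these events are pairwise disjoint. Since $(1-\frac1{2f})^f\ge\frac12$, each of them has probability at least
$$(2f)^{-|A(P)|}\Big(1-\frac1{2f}\Big)^{5f\ell}\ge f^{-a}\,2^{-6\ell}.$$
So at most $2^{6\ell}f^a$ paths were chosen, and we may take $C=6^3\cdot2^6$.
\end{proof}

\begin{lemma}[Dispersion for Thin Paths]\label{lem:thin}
For all nodes $x,v,y$, there are at most $\sqrt{C^3f}$ nodes $u$ for which $xuvy$ is thin.
\end{lemma}
\begin{proof}
Mark the middle edge of each $x\leadsto y$ path in $\T$. Since $k\ge3$, these paths are admissible. Each is determined by its skeleton, so Lemma~\ref{lem:disp} shows that there are at most $C^3f$ of them.

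Let $L=|\{u':xu'vy\in\T\}|$, and let $U$ be the set of nodes $u$ for which $xuvy$ is thin. Then $|U|\le L$. By thinness, each $u\in U$ is the second node of at least $L$ of the $x\leadsto y$ paths in $\T$. Therefore $|U|^2\le|U|\,L\le C^3f$.
\end{proof}

\subsection{Putting it Together}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Let $p=4\lambda n/m$. If $Cpf>1/2$, then $m=O(\lambda fn)$ and we are done. So assume $Cpf\le1/2$. Lemma~\ref{lem:count} then gives $\sum_Zp^{|Z|}\ge n$. We bound this sum from above.

A Type I certificate is determined by its length, its endpoints and its skeleton, because every internal node lies on a marked edge. If it has $\ell$ edges, then at most $\ell-\frac{k+1}2+\frac k{\log2f}$ of them are marked. Note that $f^{k/\log2f}\le2^k$. By Lemma~\ref{lem:disp},
$$\sum_{Z\text{ of Type I}}p^{|Z|}\ \le\ 2^kn^2f^{-(k+1)/2}\sum_{\ell=k}^{2k}(Cpf)^\ell\ \le\ 2^{k+1}n^2(Cp)^kf^{(k-1)/2}.$$

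A Type II certificate has $(k-2)/2$ marked edges. So there are at most $n^2C^kf^{(k-2)/2}$ choices for its endpoints and skeleton, and these determine every node of the path except $v_1$. There are then at most $2\Delta$ choices for the extra edge. By Lemma~\ref{lem:thin}, at most $\sqrt{C^3f}$ choices remain for $v_1$. Hence
$$\sum_{Z\text{ of Type II}}p^{|Z|}\ \le\ 2C^{3/2}\,(p\Delta)\cdot n^2(Cp)^kf^{(k-1)/2}.$$
The second assumption of Section~\ref{sec:prelim} gives $p\Delta\le24\lambda=O(k)$.

Adding the two bounds, we find an absolute constant $C'$ such that
$$n\le n^2(C'p)^kf^{(k-1)/2}.$$
Thus $1/p\le C'n^{1/k}f^{\frac12-\frac1{2k}}$, and
$$m=\frac{4\lambda n}{p}=O\big(\lambda\,f^{\frac12-\frac1{2k}}n^{1+1/k}\big).$$
Since $\lambda=O(\min\{k,\log2f\})$ in the ordered case and $\lambda=O(1)$ in the metric case, the theorem follows.
\end{proof}

\end{document}
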